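\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\Bun}{\on{Bun}}
\nc{\tBun}{\widetilde{\on{Bun}}}
\nc{\Eis}{\on{Eis}}
\nc{\CT}{\on{CT}}
\nc{\CTb}{\overline{\on{CT}}}
\nc{\Av}{\on{Av}}
\nc{\IC}{\on{IC}}
\nc{\Hom}{\on{Hom}}
\nc{\Sh}{\on{Sh}}
\nc{\Pic}{\on{Pic}}
\nc{\Fq}{{\mathbb F}_q}
\nc{\Fqb}{\overline{\mathbb F}_q}
\nc{\Ql}{\overline{\mathbb Q}_\ell}
\nc{\DD}{{\mathbb D}}
\nc{\F}{{\mathcal F}}
\nc{\cB}{{\mathcal B}}
\nc{\cH}{{\mathcal H}}
\nc{\cK}{{\mathcal K}}
\nc{\cL}{{\mathcal L}}
\nc{\fS}{{\mathfrak S}}
\nc{\la}{\langle}
\nc{\ra}{\rangle}

\begin{document}

\title[Parabolic geometric Eisenstein series]{The functional equation for parabolic geometric Eisenstein series}
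\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{Motivation}

\sssec{}
Let $X$ be a curve over $\Fq$, let $G$ be a reductive group, and let $P$ be a parabolic subgroup with Levi subgroup $M$. Braverman and Gaitsgory \cite{BG} used Drinfeld's compactification $\tBun_P$ to construct the geometric Eisenstein series functor
$$\Eis_P:\Sh(\Bun_M)\to\Sh(\Bun_G).$$
For a Borel subgroup $B$ they proved a functional equation: on \emph{regular} sheaves, $\Eis_B$ is invariant under a twisted action of the Weyl group \cite[Theorem 2.1.8]{BG}. Their proof reduces to semisimple rank one, where the Fourier transform is available. No such reduction exists for a general $P$, and the functional equation in that case was left open in \cite{BG}.

They also conjectured that $\Eis_B$ takes regular perverse sheaves to perverse sheaves, and irreducible ones to irreducible ones \cite[Conjecture 2.1.10]{BG}.

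\sssec{}
We prove the functional equation for all parabolic subgroups, with no restriction on the characteristic. We also settle the conjecture. Its first half is true. Its second half is false, already for $SL(2)$, and we determine exactly when it holds.

\ssec{Survey of the main results}

\sssec{}
We call a sheaf $S$ on $\Bun_M$ regular if the geometric L-series attached to the pieces of $\check{\mathfrak g}/\check{\mathfrak m}$ act on $S$ as polynomials. For a torus this agrees with the notion of \cite{BG}. Let $P$ and $Q$ be parabolics with Levi subgroup $M$. Theorem~\ref{fe} says that for every pure regular $S$,
$$\Eis_P(S)\simeq\Eis_Q(\tau_{P,Q}S),$$
where $\tau_{P,Q}$ is a central twist by the canonical bundle. Regularity is needed only along the roots that separate $P$ from $Q$. The sheaf $S$ need not be cuspidal or a Hecke eigensheaf.

Theorem~\ref{funct} gives an isomorphism of \emph{functors} on the triangulated category generated by the simple regular cuspidal sheaves. More generally, it applies to simple regular sheaves that extend cleanly from a given open substack of finite type. For $M=T$ this category consists of all regular sheaves.

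\sssec{}
On these categories $\Eis_P$ is exact (Theorem~\ref{exact}). For simple regular cuspidal $S$ and $S'$ we prove (Theorem~\ref{hom}) that
$$\dim\Hom(\Eis_PS,\Eis_PS')=\#\{w\in N_G(M)/M\mid w\cdot S'\simeq S\}.$$
The case $M=T$ decides the conjecture (Theorem~\ref{princ}).

\sssec{}
Our isomorphisms are constructed over $\Fqb$. For sheaves that are not clean we obtain the functional equation one object at a time, and its functoriality remains open. We also do not prove an analog of the compatibility with Hecke functors in \cite[2.1.9]{BG}.

\sssec{}
The principal functional equation goes back to Laumon \cite{La1} for $GL(n)$. The perversity of $\Eis_B(S)$ was proved in \cite[Theorem 1.5]{BG2} when $S$ is the local system attached to a regular $\check T$-local system. Variants of the principal theory are studied in \cite{Ly} and \cite{Ham}. For parabolic Eisenstein series of D-modules in characteristic zero, and their place in the geometric Langlands equivalence, see \cite{FH} and \cite{GLC}. We do not use that equivalence.

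Our geometric inputs are \cite{BG}, \cite{BFGM} and \cite{DG}. For cuspidal $S$, Theorem~\ref{fe} is a short step from \cite{BFGM} and the classical functional equation; more work is needed for arbitrary $S$ and for functoriality. The averaging functors come from \cite{FGV}. The idea of combining cleanness with the affineness of the Hecke correspondence is taken from \cite{ST}. The use of symmetric groups in Proposition~\ref{avperv} is the standard nilpotence argument of \cite{Ki}. The failure of irreducibility agrees with the picture of geometric endoscopy in \cite{FW}.

\ssec{Contents}

\sssec{}
Section 1 contains definitions and the results that we quote. The theorems are stated in Section 2. In Section 3 we prove Theorem~\ref{fe} by a computation with functions. In Section 4 we study clean sheaves and prove Theorems~\ref{exact} and \ref{hom}. In Section 5 we construct the functorial isomorphism, first in very unstable degrees and then in general. Section 6 treats the principal case.

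\ssec{Conventions}

\sssec{The group and the curve}
The curve $X$ is smooth, complete and geometrically connected, of genus $g$, with canonical bundle $\Omega$. The group $G$ is split, and $[G,G]$ is simply connected. All parabolic and Levi subgroups contain a fixed split maximal torus $T$. We write $U(P)$ for the unipotent radical of $P$ and $P^-$ for the opposite parabolic.

\sssec{Sheaves}
A sheaf is a complex of $\Ql$-adic Weil sheaves, bounded and constructible on each open substack of finite type. We freely replace $\Fq$ by a finite extension. The symbols $\Hom$ and $\simeq$ always refer to sheaves over $\Fqb$. Cohomological degrees and the functors $h^i$ refer to the perverse t-structure. Eisenstein series functors are applied to sheaves living on finitely many connected components.

A \emph{simple} sheaf is a geometrically irreducible perverse sheaf. The \emph{constituents} of $S$ are the simple subquotients of the $h^i(S)$. Weights refer to a fixed isomorphism $\Ql\simeq{\mathbb C}$. By \cite{LLaf}, a simple sheaf has a Weil structure that is pure of weight $0$, and we always choose one. We use the decomposition theorem and the relative hard Lefschetz theorem (\cite{BBD}, \cite{Su}).

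Put $\la n\ra=[n](\frac n2)$ and $v=-q^{1/2}$. Then $\la 1\ra$ preserves weights and multiplies trace functions by $v^{-1}$. In all classical normalizations we use $v$ as the square root of $q$.

\sssec{Pure sheaves and their traces}\label{cheb}
\emph{Two pure sheaves of the same weight, with the same trace functions over all finite extensions of $\Fq$, are isomorphic.} Indeed, they have the same class in the Grothendieck group \cite[1.1.2]{La2}, the weights separate the different $h^i$, and a pure sheaf is geometrically the sum of its shifted semisimple cohomologies. If the stack is not of finite type, the splittings over its finite type open substacks form an inverse system of finite-dimensional affine spaces, so they can be chosen compatibly.

\section{Averaging functors and Eisenstein series}

\ssec{Regular sheaves}

\sssec{}
For $V\in\on{Rep}(\check M)$ and $x\in X$, let $H_{V,x}$ be the Hecke functor on $\Sh(\Bun_M)$. It commutes with Verdier duality $\DD$ and preserves purity and weights. A central cocharacter $\lambda$ of $M$ is a character of $\check M$, and $H_{\lambda,x}$ is the direct image under $\F_M\mapsto\F_M(\lambda\cdot x)$. We index the components of $\Bun_M$ by the characters of $Z(\check M)$, in such a way that $H_{V,x}$ adds $\beta$ to the degree if $Z(\check M)$ acts on $V$ by $\beta$.

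Letting the points move, we get a sheaf $H^{(n)}_V(S)$ on $\Bun_M\times X^n$ with fibers $H_{V,x_1}\cdots H_{V,x_n}(S)$. It is equivariant under the symmetric group $\fS_n$. We use the sign convention of the geometric Satake equivalence, so that the action on the fiber $H_{V^{\otimes n},x}(S)$ at $(x,\dots,x)$ is induced by the permutation action on $V^{\otimes n}$.

Let $A_V(S)$ be the direct image of $H_V^{(1)}(S)$ to $\Bun_M$. The iterate $A_V^n(S)$ is the direct image of $H^{(n)}_V(S)$. Define
$$\Av^n_V(S)=\big(A^n_V(S)\big)^{\fS_n}\la n\ra,$$
and put $\Av_V^n=0$ for $n<0$. These functors commute with one another, with Hecke functors and with $\DD$, and they preserve purity and weights. The right adjoint of $A_V$ is $A_{V^*}\la2\ra$, and $\Av_V^{n+1}$ is a direct summand of $\Av^1_V\Av_V^n$.

\sssec{}
Let $\Sigma_M$ be the set of non-zero weights of $Z(\check M)$ on $\check{\mathfrak g}$. For $\beta\in\Sigma_M$ let $V_\beta$ be the weight space, and put
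$$\Av^n_\beta=\Av^n_{V_\beta},\qquad N_\beta=(2g-2)\dim V_\beta .$$
Let $\tau_\beta$ be the direct image under $\F_M\mapsto\F_M\otimes\Omega^{\det V_\beta}$, where $\det V_\beta$ is viewed as a central cocharacter of $M$.

Let $\Sigma(P)\subset\Sigma_M$ be the set of weights occurring in $\check{\mathfrak u}(P)$. For parabolics $P,Q$ with Levi subgroup $M$ put
$$\Sigma(P,Q)=\Sigma(P)-\Sigma(Q),\qquad
\tau_{P,Q}=\prod_{\beta\in\Sigma(P,Q)}\tau_\beta,\qquad
\varepsilon_{P,Q}=\prod_{\beta\in\Sigma(P,Q)}\Av_\beta^{N_\beta}.$$

\medskip\noindent{\bf Definition.}
A sheaf $S$ on $\Bun_M$ is \emph{$\beta$-regular} if $\Av^n_\beta S=\Av^n_{-\beta}S=0$ for $n\gg0$. It is \emph{$(P,Q)$-regular} if this holds for all $\beta\in\Sigma(P,Q)$, and \emph{regular} if it holds for all $\beta\in\Sigma_M$.
\medskip

These conditions are stable under $\DD$, Hecke and averaging functors, and passage to direct summands.

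\ssec{Recollections}

\sssec{}
Let $\mathfrak p,\mathfrak q$ be the maps from $\Bun_P$ to $\Bun_G$ and $\Bun_M$, and let $\tilde{\mathfrak p},\tilde{\mathfrak q}$ be their extensions to $\tBun_P$. Let $d$ be the relative dimension of $\mathfrak q$. Put
\begin{gather*}
\Eis_P(S)=\tilde{\mathfrak p}_!(\IC_{\tBun_P}\otimes\tilde{\mathfrak q}^*S)\la-\dim\Bun_M\ra,\\
\Eis'_P=\mathfrak p_!\mathfrak q^*\la d\ra,\qquad
\CT_P=\mathfrak q_!\mathfrak p^*\la d\ra,\qquad
\CT^*_P=\DD\circ\CT_P\circ\DD .
\end{gather*}
The functor $\CT_P^*$ is right adjoint to $\Eis'_P$.

By \cite{BG}, the map $\tilde{\mathfrak p}$ is projective on each component, $\IC_{\tBun_P}$ is universally locally acyclic (ULA) over $\Bun_M$, and $\Eis_P$ commutes with $\DD$ and preserves purity and weights. For $V\in\on{Rep}(\check G)$ we have \cite[Theorem 2.3.7]{BG}
\begin{equation}\label{hecke}
H_{V,x}\circ\Eis_P\simeq\Eis_P\circ H_{V|_{\check M},x}.
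\end{equation}

\sssec{}\label{strata}
The stack $\tBun_P$ is stratified by the defect $\theta$. The stratum of defect $\theta$ is $\Bun_P\times_{\Bun_M}\cH^{+,\theta}$, where $\cH^{+,\theta}$ is the stack of positive modifications of $M$-bundles of degree $\theta$. A sheaf $K$ on a stack of modifications, with projections $h_1,h_2$, is the \emph{kernel} of the functor $S\mapsto h_{2!}(K\otimes h_1^*S)\la-\dim\Bun_M\ra$. Exchanging $h_1$ and $h_2$ gives the \emph{transposed} functor. The transpose of $\Av^n_\beta$ is $\Av^n_{-\beta}$.

By \cite[Theorem 4.5 and its corollaries]{BFGM}, the $*$-restriction of $\IC_{\tBun_P}$ to this stratum is the pull-back, shifted by $\la d\ra$, of the kernel of
\begin{equation}\label{B}
\cB^\theta=\bigoplus_{\sum n_\beta\beta=\theta}\ \prod_{\beta\in\Sigma(P)}\Av_\beta^{n_\beta}\la n_\beta\ra .
\end{equation}
Hence there is a map $\Eis'_PS\to\Eis_PS$ whose cone is a successive extension of the sheaves $\Eis'_P(\cB^\theta S)$, $\theta\ne0$. For regular $S$ only finitely many of them are non-zero.

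The Zastava space $Z\subset\tBun_P\times_{\Bun_G}\Bun_{P^-}$ is the open substack where the two reductions are generically transversal. Comparing the two $M$-bundles gives maps $\pi:Z^\theta\to\cH^{+,\theta}$. By the contraction argument of \cite[Section 5]{BFGM}, the sheaf $\pi_!\IC_{Z^\theta}$ is Verdier dual to the kernel of $\cB^\theta$.

\sssec{}\label{braden}
By \cite{DG}, we have $\mathfrak q_!\mathfrak p^*\simeq\mathfrak q^-_*(\mathfrak p^-)^!$, where the maps on the right belong to $P^-$. That paper is written for D-modules, but its second proof \cite[Section 4]{DG} applies to Weil sheaves. One adds a deep level structure at a point and lets ${\mathbb G}_m$ act on it by a central cocharacter of $M$ defining $P$. The fixed locus, attractor and repeller classify $M$-, $P$- and $P^-$-bundles with level structure, and the assertion becomes Braden's theorem \cite{Br}.

The functor $\mathfrak q_!\mathfrak p^*$ does not raise weights and $\mathfrak q^-_*(\mathfrak p^-)^!$ does not lower them. Therefore \emph{$\CT_P$ and $\CT^*_P$ preserve purity and weights}.

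\sssec{}
Let $j:U\hookrightarrow\Bun_M$ be an open substack of finite type. We call $S$ \emph{$U$-clean} if $j_!j^*S=S=j_*j^*S$, and \emph{clean} if it is $U$-clean for some $U$. Cleanness is preserved by Hecke and averaging functors and by passage to direct summands.

A sheaf $S$ is \emph{cuspidal} if $\CT_RS=0$ for all proper parabolics $R\subset M$. By \ref{braden}, $\DD S$ is then cuspidal as well. Each component of $\Bun_M$ contains a single $U$ such that all cuspidal sheaves on that component are $U$-clean \cite[Appendix B]{DG}. Indeed, by reduction theory, a bundle outside a suitable $U$ is the unique point of a fiber of $\mathfrak q$ for some proper $R$. The stalk of $S$ there is a shifted stalk of $\CT_RS$.

\section{Main results}

\ssec{The functional equation}

Let $P$ and $Q$ be parabolics with Levi subgroup $M$.

\begin{thm}\label{fe}
Let $S$ be a pure $(P,Q)$-regular sheaf on $\Bun_M$. Then
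$$\Eis_P(S)\simeq\Eis_Q(\tau_{P,Q}S),$$
and the two sides have the same trace functions. Moreover, $\varepsilon_{P,Q}S\simeq\tau_{P,Q}S$.
\end{thm}

For example, let $S$ be a Hecke eigensheaf with eigenvalue $E$, pure on each component. Then $\Av^n_VS\simeq S\otimes\on{Sym}^nR\Gamma(X,V_E)\la n\ra$. So $S$ is $(P,Q)$-regular if $H^0$ and $H^2$ of $(V_\beta)_E$ vanish for all $\beta\in\Sigma(P,Q)$. Summing over the components, we obtain $\Eis_P(S)\simeq\Eis_Q(S)$.

\begin{thm}\label{funct}
Let $U_0\subset\Bun_M$ be an open substack of finite type. On the triangulated category of sheaves whose constituents are $U_0$-clean and $(P,Q)$-regular, there is an isomorphism of functors
$$\Eis_P\simeq\Eis_Q\circ\,\varepsilon_{P,Q}.$$
In particular, there is such an isomorphism on the category of sheaves whose constituents are cuspidal and $(P,Q)$-regular.
\end{thm}

\ssec{Perversity and irreducibility}

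\begin{thm}\label{exact}
If $S$ is simple, clean and regular, then $\Eis_P(S)$ is a clean semisimple perverse sheaf. Hence $\Eis_P$ is exact on sheaves with clean regular constituents.
\end{thm}

Cleanness cannot be omitted, see \ref{example}.

\sssec{}
The group $W(M)=N_G(M)/M$ acts on isomorphism classes of sheaves on $\Bun_M$ by
$$w\cdot S=\tau_{wP,P}(wS).$$
For $M=T$ this is the twisted action of \cite[2.1.7]{BG}. Since $\Eis_{wP}(wS)=\Eis_P(S)$, Theorem~\ref{fe} gives $\Eis_P(w\cdot S)\simeq\Eis_P(S)$ for pure regular $S$.

\begin{thm}\label{hom}
Let $S$ and $S'$ be simple, cuspidal and regular. Then
$$\dim\Hom(\Eis_PS,\Eis_PS')=\#\{w\in W(M)\mid w\cdot S'\simeq S\}.$$
In particular, $\Eis_P(S)$ is simple if and only if the stabilizer of $S$ in $W(M)$ is trivial.
\end{thm}

\ssec{The principal case}

For a coroot $\alpha$, let $\mathfrak f^\alpha:\Bun_T\to\Bun_{T/\alpha({\mathbb G}_m)}$ be the projection. In \cite{BG}, a sheaf $S$ is called regular if $\mathfrak f^\alpha_!S=0$ for all $\alpha$.

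\begin{thm}\label{princ}
{\em (a)} A sheaf $S$ on $\Bun_T$ is $\alpha$-regular if and only if $\mathfrak f^\alpha_!S=0$. In this case all its constituents are $\alpha$-regular.

{\em (b)} For every regular perverse sheaf $S$ on $\Bun_T$, the sheaf $\Eis_B(S)$ is perverse.

{\em (c)} If $S$ is simple and regular, then $\Eis_B(S)$ is simple if and only if $w\cdot S\not\simeq S$ for all $w\neq1$.

{\em (d)} Let $G=SL(2)$, $g\ge1$ and $q$ odd. There is a simple regular $S$ for which $\Eis_B(S)$ is the sum of two non-isomorphic simple sheaves.
\end{thm}

By (d), the irreducibility statement for semisimple rank one in the remark following \cite[Conjecture 2.1.10]{BG} also requires the condition in (c).

\section{The computation with functions}

\ssec{The classical theory}

\sssec{}
Let $L$ be a Levi subgroup. We pair functions on $\Bun_L(\Fq)$ by
$$(f,h)=\sum_y f(y)h(y)/|\on{Aut}y|,$$
and denote operators on functions by the same symbols as the corresponding functors. Let $\cH_L$ be the commutative algebra generated by the Hecke operators at all closed points. Put
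$$\Lambda_V(t)=\sum_n\Av^n_V\,t^n=\prod_{x\in|X|}\det\big(1-(t/v)^{\deg x}g_x\mid V\big)^{-1}\in\cH_L[[t]],$$
where $g_x$ is the Satake parameter at $x$. Write $\Lambda_\beta=\Lambda_{V_\beta}$ and $\Lambda_P=\prod_{\beta\in\Sigma(P)}\Lambda_\beta$.

The transpose of $\Lambda_V$ is $\Lambda_{V^*}$. For a parabolic $R$ with Levi subgroup $L$, the operators $\Eis'_R$ and $\CT_R$ are transposes of each other, and they intertwine $\Lambda_V$ with $\Lambda_{V|_{\check L}}$. By \eqref{B},
\begin{equation}\label{EisL}
\Eis_P=\Eis'_P\circ\Lambda_P(v^{-1}).
\end{equation}

\sssec{}\label{span}
Let $C_L$ be the space of finitely supported cuspidal functions on $\Bun_L(\Fq)$. By \cite{Har}, the cuspidal functions on one component are supported on a fixed finite set.

\emph{A function $\phi$ on $\Bun_G(\Fq)$ vanishes if $(\phi,\Eis'_Rh)=0$ for all parabolics $R\subseteq G$ and all $h\in C_L$.} Indeed, by induction $\CT_R\phi=0$ for all proper $R$. So the restriction of $\phi$ to any component lies in $C_G$, and we can pair $\phi$ with the complex conjugate of this restriction.

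\sssec{}
For $L\subset M$, let $\Sigma_L(P)$ be the set of weights of $Z(\check L)$ on $\check{\mathfrak u}(P)$. Let $R\subseteq G$ be any parabolic with Levi subgroup $L$, and let $h\in C_L$. The constant term formula \cite[II.1.7]{MW} and the Gindikin--Karpelevich formula \cite{Lan} give
\begin{equation}\label{CT}
\CT_P\Eis'_R(h)=\sum_w\Eis'_{wR\cap M}\Big(\prod_{\beta\in\Sigma(wR)\cap\Sigma_{wL}(P^-)}
\frac{v^{-N_\beta}\Lambda_\beta(v)}{\Lambda_\beta(v^{-1})}\; wh\Big).
\end{equation}
Here $w$ runs over the classes in $W_M\backslash W/W_L$ with $wL\subset M$. The factor $v^{-N_\beta}$ accounts for the volume of the integral ad\`eles. Each quotient is expanded in the direction of $\beta$, so the sum is finite on each component of $\Bun_M$.

\sssec{}
Let $\Xi$ be the lattice of translations by $\lambda\cdot x$, where $x$ is a fixed closed point and $\lambda$ runs over the central cocharacters of $L$. By \cite{VLaf}, the Satake parameters of a $\Xi$-invariant cuspidal eigenform on $\Bun_L(\Fq)$ come from an $\check L$-local system on $X$. Grothendieck's functional equation, with its constant computed by the product formula \cite[3.2.1.1]{La2}, shows that on such an eigenform
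\begin{equation}\label{Lfe}
\Lambda_\beta(t)=t^{N_\beta}\,\tau_\beta\,\Lambda_{-\beta}(t^{-1})
\end{equation}
as rational functions of $t$.

\ssec{Consequences of regularity}

For an arbitrary function $\phi$ on $\Bun_L(\Fq)$, consider the ideal
$$I_\phi=\{a\in\cH_L\mid(\phi,a\,C_L)=0\}.$$

\begin{lem}\label{ideal}
Suppose that $\Av^m_{-\beta}\phi=0$ for all $m\geq m_0$. Then \eqref{Lfe} holds coefficient by coefficient in $\cH_L/I_\phi$.
\end{lem}

\begin{proof}
Put $\delta_n=\Av^n_\beta-\tau_\beta\Av_{-\beta}^{N_\beta-n}$ for $n\in{\mathbb Z}$. We must show that $\delta_n\in I_\phi$.

The algebra $\cH_L$ is graded by the degree, and $\delta_n$ is homogeneous. The algebra is stable under adjoints $a\mapsto a^*$ for the hermitian product on $C_L$. Its degree zero part $\cH_L^0$ therefore acts semisimply on the finite-dimensional graded pieces of $C_L$. It suffices to prove that $(\phi,\delta_nh)=0$ when $h$ is a homogeneous eigenvector of $\cH^0_L$. Let $\chi$ be its character.

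Suppose first that $\chi(aa^*)\ne0$ for $a=\Av_\beta^m$ with some $m\ge m_0$. Then $h\in aC_L$, so $\delta_nh\in aC_L$. Since $a\in I_\phi$ by assumption, we are done.

Suppose now that $\chi(aa^*)=0$ for all such $a$. The sum of the $\Xi$-translates of $h$ is a non-zero $\Xi$-invariant cusp form with character $\chi$. So there is a $\Xi$-invariant cuspidal eigenform on which $\cH_L^0$ acts by $\chi$. On it $\Av^m_\beta$ vanishes for $m\geq m_0$. Thus $\Lambda_\beta(t)$ is a polynomial, and \eqref{Lfe} shows that $\delta_n$ vanishes on this eigenform. Hence $\chi(\delta_n^*\delta_n)=0$, and $\delta_nh=0$.
\end{proof}

A product of L-functions may be a polynomial although its factors have poles. The next lemma uses purity to rule out such cancellation.

\begin{lem}\label{nocancel}
Let $S$ be a pure $\gamma$-regular sheaf on $\Bun_M$, with trace function $f$. Let $R\subseteq M$ be a parabolic with Levi subgroup $L$, and let $\beta\in\Sigma_L$ restrict to $\pm\gamma$. Then $\Av^m_\beta\CT_Rf=0$ for $m\gg0$.
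\end{lem}

\begin{proof}
We may assume that $\beta$ restricts to $\gamma$. Write $V_\gamma|_{\check L}=\bigoplus_iV_{\beta_i}$ with $\beta_1=\beta$. For $m\gg0$ we have, over every finite extension of $\Fq$,
$$0=\CT_R\Av^m_\gamma f=\sum_{\sum m_i=m}\ \prod_i\Av^{m_i}_{\beta_i}\CT_Rf .$$
By \ref{braden}, the terms on the right are trace functions of pure sheaves of one and the same weight. By \ref{cheb} the direct sum of these sheaves is zero. Take the term with $m_1=m$.
\end{proof}

\begin{cor}\label{poly}
Let $S$ be pure and $\gamma$-regular, with trace function $f$. Then
$$\Lambda_\gamma(t)f=t^{N_\gamma}\tau_\gamma\Lambda_{-\gamma}(t^{-1})f.$$
Hence $\Av_\gamma^nS=0$ for $n>N_\gamma$, and $\Av_\gamma^{N_\gamma}S\simeq\tau_\gamma S$.
\end{cor}

\begin{proof}
By \ref{span} for the group $M$, it is enough to pair both sides with $\Eis'_Rh$. Put $\phi=\CT_Rf$. After transposition, the required identity is the product of the identities \eqref{Lfe} for the weights $-\beta_i$, taken modulo $I_\phi$. These hold by Lemmas~\ref{nocancel} and \ref{ideal}. The last assertion follows from \ref{cheb}.
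\end{proof}

\ssec{Proof of Theorem~\ref{fe}}

The statement about $\varepsilon_{P,Q}$ follows from Corollary~\ref{poly}. Let $f$ be the trace function of $S$ over any finite extension of $\Fq$. By \ref{cheb} and \ref{span}, it remains to show that $\Eis_Pf$ and $\Eis_Q\tau_{P,Q}f$ have the same pairing with each $\Eis'_Rh$.

By \eqref{EisL} and \eqref{CT},
$$(\Eis_Pf,\Eis'_Rh)=\big(f,\Lambda_{P^-}(v^{-1})\CT_P\Eis'_Rh\big)
=\sum_w\big(\phi_w,\,Y_{P,w}\,wh\big),$$
where $\phi_w=\CT_{wR\cap M}f$ and
$$Y_{P,w}=\prod_{\beta\in\Sigma_{wL}(P^-)}y_\beta,\qquad
y_\beta=\begin{cases}v^{-N_\beta}\Lambda_\beta(v)&\text{if }\beta\in\Sigma(wR),\\
\Lambda_\beta(v^{-1})&\text{if }-\beta\in\Sigma(wR).\end{cases}$$
The set of $w$, the functions $\phi_w$ and the series $y_\beta$ do not depend on $P$. So the same computation gives
$$(\Eis_Q\tau_{P,Q}f,\Eis'_Rh)=\sum_w\big(\phi_w,\,\tau_{P,Q}^{-1}Y_{Q,w}\,wh\big).$$

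One obtains $Y_{Q,w}$ from $Y_{P,w}$ by replacing $y_{-\beta}$ with $y_\beta$ for each $\beta$ that restricts to an element of $\Sigma(P,Q)$. For such $\beta$, Lemmas~\ref{nocancel} and \ref{ideal} show that modulo $I_{\phi_w}$ both series are finite and satisfy $y_\beta=\tau_\beta y_{-\beta}$. (Put $t=v$ in \eqref{Lfe} if $\beta\in\Sigma(wR)$, and $t=v^{-1}$ otherwise.) The product of these $\tau_\beta$ is $\tau_{P,Q}$. Hence $Y_{Q,w}\equiv\tau_{P,Q}Y_{P,w}$, and the two sums agree term by term. \qed

\section{Clean sheaves}

\ssec{Exactness of Hecke and averaging functors}

The first proposition will be applied both to $M$ and to $G$.

\begin{prop}\label{good}
Let $S$ be a simple clean sheaf on $\Bun_M$. Then $H_{V,x}(S)$ and $H_V^{(n)}(S)[n]$ are semisimple perverse sheaves for all $V$, $x$ and $n$.
\end{prop}

\begin{proof}
Let $S$ be $U$-clean.

\smallskip\noindent{\bf Step 1.}
\emph{There is a constant $c$ such that $H_{V,x}(S)|_U$ lives in degrees $\geq-c$ for all $V$.}

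Write $U$ as the quotient of a scheme $Y$ by a connected affine group, and let $y:Y\to\Bun_M$ be the natural map. The ordinary cohomology sheaves of $y_!\Ql$ are constant on $U$, and the lowest one has rank one. So there is a map $S[-i_0]\to y_!y^*S$ whose cone is a successive extension of sheaves $S[-i]$ with $i>i_0$. Hence the lowest cohomology of $H_{V,x}(S)|_U$ embeds into the corresponding cohomology of $H_{V,x}(y_!y^*S)[i_0]|_U$.

Up to a fixed shift, the latter sheaf is $pr_!(K_V\otimes y^*S)$. Here $pr:U\times Y\to U$ is the projection, and $K_V$ is the $!$-direct image to $U\times Y$ of a perverse sheaf on the pull-back of a bounded Hecke stack. The map from a bounded Hecke stack to $\Bun_M\times\Bun_M$ is affine, since it classifies isomorphisms over $X-x$ with bounded poles at $x$. By Artin's theorem, $K_V$ lives in degrees $\ge0$. Tensoring with $y^*S$ and applying $pr_!$ lower degrees by an amount independent of $V$.

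\smallskip\noindent{\bf Step 2.}
The sheaf $H_{V,x}(S)$ is pure. Let $a(V)$ be the largest $a$ with $h^{-a}\neq0$. By hard Lefschetz $h^{-a}\simeq h^a$, so by the decomposition theorem
$$0\ne\Hom\big(H_{V,x}S,H_{V,x}S[-2a(V)]\big)=\Hom\big(S,H_{V^*\otimes V,x}S[-2a(V)]\big).$$
The last group can be computed on $U$. So $H_{V^*\otimes V,x}(S)|_U$ has cohomology in some degree $\le-2a(V)$. Thus $2a(V)\le c$ and $a(V^*\otimes V)\ge2a(V)$ for every $V\neq 0$. Iterating, we get $a(V)=0$, so $H_{V,x}(S)$ is perverse.

\smallskip\noindent{\bf Step 3.}
The simple summands of $H_{V,x}(S)$ are again clean. So all fibers of $H^{(n)}_V(S)$ over $X^n$ are perverse, and $H_V^{(n)}(S)[n]$ lives in degrees $\le0$. The same holds for $\DD S$, which gives the opposite inequality. Semisimplicity follows from purity.
\end{proof}

\begin{prop}\label{avperv}
Let $S$ be simple, clean and regular. Then $\Av^n_\beta S$ is perverse for all $\beta$ and $n$. Hence $\cB^\theta S$ lives in degrees $\le-1$ for $\theta\ne0$.
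\end{prop}

\begin{proof}
The simple summands of $\Av^1_\beta S$ are clean and regular, so by induction it suffices to treat $n=1$. Put $V=V_\beta$. By Proposition~\ref{good}, $A_V$ takes semisimple clean perverse sheaves to sheaves in degrees $[0,2]$. By hard Lefschetz it is enough to show that $h^0(A_VS)=0$.

Suppose not. Since $h^0(A_VS)\simeq h^2(A_VS)$, we have
$$\Hom(S,A_{V^*}A_VS)=\Hom(A_VS,A_VS[-2])\neq0.$$
Put $a=h^0A_V$ and $a^*=h^0A_{V^*}$. These are commuting additive functors on semisimple clean perverse sheaves, and $S$ is a direct summand of $a^*aS$. So $S$ is a summand of $(a^*)^ka^kS$ for every $k$. In particular $a^kS=h^0(A_V^kS)$ is never zero.

The pull-back of $h^0(A^k_VS)$ to $\Bun_M\times X^k$ maps to $H^{(k)}_V(S)$. After a shift by $[k]$ this is an embedding of perverse sheaves \cite[4.2.6]{BBD}, and it is split by semisimplicity. Restricting to $(x,\dots,x)$, we get an $\fS_k$-equivariant embedding
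$$h^0(A_V^kS)\hookrightarrow H_{V^{\otimes k},x}(S).$$
So the representations of $\fS_k$ occurring in $h^0(A^k_VS)$ have Young diagrams with at most $\dim V$ rows.

Choose $m$ with $\Av_V^mS=0$. For $k\geq m$ we have $(A_V^kS)^{\fS_m}=0$, so all rows of these diagrams have length $<m$. This is impossible for $k\ge m\dim V$.
\end{proof}

\begin{lem}\label{homlem}
Let $S$ be simple and regular, and suppose that all $\cB^\theta S$ are $U$-clean. Let $F$ be a sheaf on $\Bun_G$ such that $\CT^*_P(F)|_U$ lives in degrees $\ge0$. Then the natural map
$$\Hom(\Eis_PS,F)\to\Hom\big(S|_U,\,h^0\CT_P^*(F)|_U\big)$$
is injective. It is bijective if $F$ is pure of weight $0$.
\end{lem}

\begin{proof}
The target is $\Hom(\Eis'_PS,F)$. Let $C$ be the cone of $\Eis'_PS\to\Eis_PS$. For $\theta\neq0$, Proposition~\ref{avperv} shows that
$$\Hom(\Eis'_P\cB^\theta S,F[i])=\Hom(\cB^\theta S|_U,\CT^*_PF[i]|_U)$$
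vanishes for $i\le0$. By \ref{strata}, $\Hom(C,F)=0$, which proves injectivity.

For $i=1$ the same group is $\Hom(h^{-1}\cB^\theta S|_U,h^0\CT^*_PF|_U)$. If $F$ is pure of weight $0$, this has weight $1$, and hence so does $\Hom(C,F[1])$. As $\Hom(\Eis'_PS,F)$ has weight $0$, the connecting map between them is zero.
\end{proof}

\ssec{Very unstable degrees}

\sssec{}
Fix a central cocharacter $\lambda$ of $M$ that is positive on the roots of $U(P)$. For a divisor $D$, let $S(D)$ be the direct image of $S$ under $\F_M\mapsto\F_M(\lambda\cdot D)$. For an open substack $U$ of finite type, let $U(k)$ be the union of its translates by $\lambda\cdot D$ over all effective $D$ of degree $k$.

These translations commute with Hecke modifications. So, given $U_0$ and finitely many bounded stacks of modifications, there is a $U\supset U_0$ of finite type with the following property: for every $k$, all these modifications of points of $U_0(k)$ lie in $U(k)$. We call this \emph{enlarging} $U_0$.

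\begin{lem}\label{deep}
Let $U$ be of finite type and let $k\gg0$.

{\em (a)} The map $\Bun_{P^-}\to\Bun_G$ is smooth on the preimage of $U(k)$.

{\em (b)} Let $\F_P$ be a $P$-bundle lying over $U(k)$. Consider a point of $\tBun_P$ with the same $G$-bundle, lying over a component of $\Bun_M$ that meets $U(k)$. Then its saturation is $\F_P$.

{\em (c)} If $S$ lives on components that meet $U(k)$, then $\CT_P\Eis'_P(S)|_{U(k)}\simeq S|_{U(k)}$.
\end{lem}

\begin{proof}
Consider the vector bundle associated with an $M$-module on which $\lambda$ has weight $m$. Translation by $\lambda\cdot D$ tensors it with ${\mathcal O}(mD)$. The weights of $\lambda$ on $\on{Lie}G/\on{Lie}P^-$ are positive, so the corresponding $H^1$ vanishes for $k\gg0$. This proves (a).

Let $\omega$ be a character of $M$ that is positive on the coroots of $U(P)$, and let ${\mathcal V}^\omega$ be the Weyl module. On the quotient of ${\mathcal V}^\omega$ by its highest line, the weights of $\lambda$ are less than $m=\omega(\lambda)$. So for a constant $c$ independent of $k$, all line subsheaves of ${\mathcal V}^\omega_{\F_G}/\cL^\omega_{\F_P}$ have degree at most $(m-1)k+c$. The Pl\"ucker line of the second point has degree at least $mk-c$. For $k\gg0$ it is therefore contained in $\cL^\omega_{\F_P}$. This line determines the reduction at the generic point of $X$, which proves (b).

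By (b), the part of $\Bun_P\times_{\Bun_G}\Bun_P$ that contributes in (c) is set-theoretically the diagonal. It contributes $\mathfrak q_!\mathfrak q^*S\la2d\ra\simeq S$.
\end{proof}

\begin{prop}\label{deepsimple}
Let $U_0$ be of finite type and let $k\gg0$. For all simple regular $U_0(k)$-clean sheaves $S$ and $S'$, the sheaf $\Eis_PS$ is simple, and $\Hom(\Eis_PS,\Eis_PS')=0$ unless $S\simeq S'$.
\end{prop}

\begin{proof}
By Corollary~\ref{poly}, the $\theta$ with $\cB^\theta S\neq0$ belong to a finite set independent of $S$. Enlarge $U_0$ to $U$ so that all $\cB^\theta S$ and $\cB^\theta\DD S'$ are $U(k)$-clean. By \ref{strata} and Lemma~\ref{deep}(c),
$$\CT_P\Eis_P(\DD S')|_{U(k)}\simeq\bigoplus_\theta\cB^\theta\DD S'|_{U(k)}.$$
Dualizing and using Proposition~\ref{avperv}, we see that $\CT_P^*\Eis_P(S')|_{U(k)}$ lives in degrees $\ge0$ and has $h^0=S'|_{U(k)}$. In particular $\Eis_PS'\ne0$. By Lemma~\ref{homlem},
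$$\Hom(\Eis_PS,\Eis_PS')\subset\Hom(S,S').$$
For $S'=S$, the decomposition theorem now shows that $\Eis_PS$ is a shifted simple sheaf. The shift is zero by hard Lefschetz.
\end{proof}

\ssec{Proofs of Theorems~\ref{exact} and \ref{hom}}

\sssec{Proof of Theorem~\ref{exact}}\label{pfexact}
The sheaf $\Eis_PS$ is a finite extension of the sheaves $\Eis'_P\cB^\theta S$, so it vanishes outside an open substack of finite type. The same holds for $\DD\Eis_PS=\Eis_P\DD S$. Thus $\Eis_PS$ is clean.

Let $V$ be the irreducible $\check G$-module with extremal weight $-\lambda$, and let $V=\bigoplus_\theta V(\theta)$ be its decomposition under $Z(\check M)$. The summand $V(-\lambda)$ is the character $-\lambda$ of $\check M$. Let $D=x_1+\dots+x_k$. By \eqref{hecke}, $\Eis_PS$ is a direct summand of
$$H_{V,x_1}\cdots H_{V,x_k}\Eis_P(S(D)).$$
For $k\gg0$ the sheaf $\Eis_P(S(D))$ is simple by Proposition~\ref{deepsimple}, and it is clean. So the displayed sheaf is perverse and semisimple by Proposition~\ref{good} for $G$. \qed

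\sssec{Proof of Theorem~\ref{hom}}
Let $f$ be the trace function of $S'$. The function $\Lambda_P(v^{-1})f$ lies in $C_M$. Apply \eqref{CT} to it with $R=P$, and then Corollary~\ref{poly} to $wS'$. We get
\begin{align*}
\CT_P\Eis_Pf&=\sum_{w\in W(M)}\ \prod_{\beta\in\Sigma(wP)\cap\Sigma(P)}\Lambda_\beta(v^{-1})
\prod_{\beta\in\Sigma(wP,P)}v^{-N_\beta}\Lambda_\beta(v)\;wf\\
&=\sum_{w\in W(M)}\Lambda_P(v^{-1})\,(w\cdot f).
\end{align*}
By \ref{braden} and \ref{cheb},
$$\CT_P\Eis_PS'\simeq\bigoplus_{w,\theta}\cB^\theta(w\cdot S').$$
Apply this to $\DD S'$ and dualize. By Proposition~\ref{avperv}, $\CT^*_P\Eis_PS'$ lives in degrees $\ge0$ and has $h^0\simeq\bigoplus_ww\cdot S'$. The theorem follows from Lemma~\ref{homlem}. \qed

\sssec{An example}\label{example}
Let $G=GL(4)$, $M=GL(3)\times GL(1)$ and $g\ge2$, so that $\Sigma(P)=\{\beta\}$. Let $E$ be a geometrically non-trivial rank one local system on $X$ of finite order. Let $S^\mu$ be the simple sheaf on the component $\mu$ obtained by pulling back the corresponding local system on $\Pic$ along the determinant of the first factor. Then
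$$A_{V_\beta}S^\mu\simeq S^{\mu+\beta}\otimes H^1(X,E)[-1]\otimes(\Ql[2]\oplus\Ql\oplus\Ql[-2]).$$
The multiplicity space lies in odd degrees, so its high symmetric powers vanish. The same holds for $-\beta$, so $S^\mu$ is regular. On the other hand, $h^1(\cB^\beta S^\mu)\ne0$.

For very unstable $\mu$, Lemma~\ref{deep}(c) shows that $\CT_P\Eis_PS^\mu$ has non-zero $h^1$ on a suitable $U(k)$. Over $U(k)$ the functor $\CT_P$ is right exact, since $\mathfrak p$ is quasi-finite there by Lemma~\ref{deep}(b). So $\Eis_PS^\mu$ is not perverse.

\section{Functoriality}

In this section we prove Theorem~\ref{funct}.

\ssec{Reduction to opposite parabolics}

For $P=B$ the following lemma is \cite[Theorem 2.3.10]{BG}.

\begin{lem}\label{compos}
Let $P\subset P'$ be parabolics with Levi subgroups $M\subset M'$. There is an isomorphism of functors $\Eis_P\simeq\Eis_{P'}\circ\Eis_{P\cap M'}$.
\end{lem}

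\begin{proof}
Composition of Pl\"ucker data gives a proper map
$$\mathfrak k:\tBun_{P'}\underset{\Bun_{M'}}\times\tBun_{P\cap M'}\to\tBun_P.$$
Let $K$ be the tensor product of the pull-backs of the two IC sheaves, shifted by $\la-\dim\Bun_{M'}\ra$. It is pure of weight $0$ by the ULA property. By base change and the projection formula, it suffices to show that $\mathfrak k_!K\simeq\IC_{\tBun_P}$. By \ref{cheb} we may compare traces.

An $\Fq$-point of $\tBun_P$ is a $P$-bundle $\F_P$ together with a modification of its $M$-bundle. By \eqref{B}, the trace of $\IC_{\tBun_P}$ is given by the kernel of $\Lambda_P(v^{-1})$ at this modification. The trace of $\mathfrak k_!K$ is a sum over modifications of the $M'$-bundle induced by $\F_P$, weighted by the kernels of $\Lambda_{P'}(v^{-1})$ and $\Lambda_{P\cap M'}(v^{-1})$. Each modified $M'$-bundle inherits a reduction to $P\cap M'$. Group the terms according to the $M$-bundle of this reduction. This replaces $\Lambda_{P'}(v^{-1})$ by its Satake transform, which is $\Lambda_{\check{\mathfrak u}(P')|_{\check M}}(v^{-1})$. The product of the latter with $\Lambda_{P\cap M'}(v^{-1})$ is $\Lambda_P(v^{-1})$.
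\end{proof}

\sssec{}
Join $P$ to $Q$ by a minimal chain of adjacent parabolics $P_i$ with Levi subgroup $M$. Then $\Sigma(P,Q)$ is the disjoint union of the sets $\Sigma(P_i,P_{i+1})$. The groups $P_i$ and $P_{i+1}$ generate a parabolic, and they meet its Levi subgroup in opposite parabolics. By Theorem~\ref{fe}, each $\varepsilon_{P_i,P_{i+1}}$ takes the category in Theorem~\ref{funct} to the same category for a translate of $U_0$.

By Lemma~\ref{compos}, it is therefore enough to treat opposite parabolics. We will construct an isomorphism
$$\Eis_{P^-}\to\Eis_P\circ\,\varepsilon,\qquad\varepsilon=\varepsilon_{P^-,P},$$
on the category ${\mathcal D}(U_0)$ of sheaves with regular $U_0$-clean constituents. We may assume that $U_0$ is connected. We may also assume that $g\geq 1$, since for $g=0$ the category is zero by Corollary~\ref{poly}.

Put $N=\sum N_\beta$ and $\theta_0=\sum N_\beta\beta$, both sums being over $\Sigma(P)$. Then $N=\dim\Bun_G-\dim\Bun_M$, and $\varepsilon$ lowers the degree by $\theta_0$.

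\ssec{The construction in very unstable degrees}

\sssec{}
Enlarge $U_0$ to $U$, allowing up to two positive or negative modifications of degree at most $\theta_0$, as well as the translation $\tau_{P^-,P}$. Take $k\gg0$. We first work with $S\in{\mathcal D}(U_0(k))$. Let $\nu$ be the degree of the component carrying $\varepsilon S$.

Let $F$ be a sheaf on $\Bun_G$ vanishing outside an open substack of finite type. Define a sheaf on $\Bun_M^\nu$ by
$$\CTb(F)=\tilde{\mathfrak q}_!(\IC_{\tBun_P^\nu}\otimes\tilde{\mathfrak p}^*F)\la-\dim\Bun_M\ra.$$
By properness and the ULA property,
$$\Hom(F,\Eis_PS')=\Hom(\CTb F,S')$$
for $S'$ on $\Bun^\nu_M$. By \ref{strata}, $\CTb F$ is a finite extension of the transposes of the $\cB^\theta$ applied to $\CT_PF$. So $\CTb$ preserves purity and weights, and on functions it is the degree $\nu$ part of $\Lambda_{P^-}(v^{-1})\CT_P$.

We thus need a natural map $\CTb\,\Eis_{P^-}(S)\to\varepsilon S$.

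\sssec{}
The functor $\CTb\circ\Eis_{P^-}$ is computed on $\tBun_P^\nu\times_{\Bun_G}\tBun_{P^-}$, where we may restrict the second $M$-bundle to lie in $U_0(k)$. Let ${\mathcal Z}$ be the open substack where the two reductions are generically transversal. Its contribution ${\mathsf T}(S)$ fits into a functorial triangle
\begin{equation}\label{tri}
{\mathsf T}(S)\to\CTb\,\Eis_{P^-}(S)\to{\mathsf C}(S),
\end{equation}
where ${\mathsf C}(S)$ is the contribution of the complement.

As for the Zastava space, comparing the two $M$-bundles gives a map ${\mathcal Z}\to\cH^{+,\theta_0}$. So ${\mathsf T}$ has a kernel $\cK$ on the part of $\cH^{+,\theta_0}$ lying over $U_0(k)$. It is the $!$-direct image of the product of the two IC sheaves, shifted by $\la-\dim\Bun_M\ra$.

Stratify ${\mathcal Z}$ by the defect of the $P^-$-structure. The open stratum is the Zastava space $Z^{\theta_0}$. By Lemma~\ref{deep}(a) it is smooth over $\tBun_P$, and the sheaf to be integrated over it is $\IC_{Z^{\theta_0}}\la N\ra$. By \ref{strata}, its contribution $\cK_0$ is the part of degree $-\theta_0$ in the kernel of
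\begin{equation}\label{K0}
\bigoplus_{(n_\beta)}\ \prod_{\beta\in\Sigma(P)}\Av_{-\beta}^{n_\beta}\la N_\beta-n_\beta\ra .
\end{equation}
The summand with all $n_\beta=N_\beta$ is the kernel of $\varepsilon$.

Every other stratum is the fiber product of a smaller Zastava space with a stack of modifications, since transversality depends only on the saturation of the $P^-$-structure. This saturation lies over $U(k)$, so Lemma~\ref{deep}(a) still applies. The stratum contributes the convolution of a part of \eqref{K0} with one of the kernels \eqref{B} for $P^-$.

All these contributions are pure of weight $0$. Hence the map $\cK_0\to\cK$ splits over $\Fqb$ \cite[5.1.15]{BBD}. Choose a splitting, and compose it with the projection onto the kernel of $\varepsilon$. We obtain a morphism of functors
$$r:{\mathsf T}\to\varepsilon$$
which has a section.

\begin{lem}\label{nojunk}
We have ${\mathsf C}(S)=0$ for all $S\in{\mathcal D}(U_0(k))$.
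\end{lem}

\begin{proof}
We may assume that $S$ is simple. Let $f$ be its trace function. The first two terms of \eqref{tri} are pure of weight $0$, and ${\mathsf C}(S)$ has weights $\le0$. So the maps $h^i{\mathsf C}(S)\to h^{i+1}{\mathsf T}(S)$ vanish, and ${\mathsf C}(S)$ is pure. By \ref{cheb} it suffices to show that the first two terms have the same traces.

By the description of the strata, the trace of ${\mathsf T}(S)$ is the degree $\nu$ part of
$$v^{-N}\Lambda_{P^-}(v)\,\Lambda_{P^-}(v^{-1})f.$$
By Theorem~\ref{fe} and \eqref{EisL}, we have $\Eis_{P^-}f=\Eis'_Pf'$, where $f'=\Lambda_P(v^{-1})\tau_{P^-,P}f$. The function $f'$ is supported on $U(k)$. By Lemma~\ref{deep}(b), the only points of $\tBun^\nu_P\times_{\Bun_G}\Bun_P$ that contribute to $\CTb\,\Eis'_Pf'$ are those where the second reduction is the saturation of the first. So $\CTb\,\Eis'_Pf'$ is the degree $\nu$ part of $\Lambda_{P^-}(v^{-1})f'$. Finally, $f'=v^{-N}\Lambda_{P^-}(v)f$ by Corollary~\ref{poly}.
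\end{proof}

\sssec{}
By adjunction, $r$ now gives a morphism of functors on ${\mathcal D}(U_0(k))$,
$$\varphi_S:\Eis_{P^-}(S)\to\Eis_P(\varepsilon S).$$
Let $S$ be simple. Then $\varphi_S\ne0$, because $r$ has a section and $\varepsilon S\simeq\tau_{P^-,P}S\neq0$. By Theorem~\ref{fe}, both sides are isomorphic to $\Eis_P(\tau_{P^-,P}S)$, which is simple by Proposition~\ref{deepsimple}. So $\varphi_S$ is an isomorphism. By induction on the number of constituents, $\varphi$ is an isomorphism on all of ${\mathcal D}(U_0(k))$.

\ssec{Arbitrary degrees}

\sssec{}
Let $V$ be as in \ref{pfexact}. By \eqref{hecke},
\begin{equation}\label{dec}
H_{V,x}\Eis_P(S)=\bigoplus_\theta\Eis_P(H_{V(\theta),x}S).
\end{equation}
Let $e_x$ be the projector onto the summand with $\theta=-\lambda$.

Fix $k\gg0$ and distinct points $x_1,\dots,x_k$. Put $D=\sum x_i$ and $H_D=\prod H_{V,x_i}$. Each $e_{x_i}$ induces a projector $e_i$ on $H_D\Eis_P(S(D))$. These projectors commute, and the image of their product is $\Eis_P(S)$. To see this, recall from \cite[Theorem 4.1.5]{BG} that \eqref{dec} comes from the isotypic decomposition of the Hecke transform of the IC sheaf, on the version of $\tBun_P$ with poles at $x$. The same proof works with poles at all the $x_i$, and all the $e_i$ come from the resulting single isotypic decomposition. The same holds for $P^-$.

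\sssec{}
For $S\in{\mathcal D}(U_0)$ define $\psi_S$ to be the composition
$$\Eis_{P^-}(S)\to H_D\Eis_{P^-}(S(D))\xrightarrow{H_D(\varphi)}H_D\Eis_P(\varepsilon S(D))\to\Eis_P(\varepsilon S),$$
where the outer maps are the inclusion of, and the projection onto, the image of $e_1\cdots e_k$. This is a morphism of functors. It remains to show that it is an isomorphism when $S$ is simple.

The sheaves $H_{V(\theta),x_i}S(D)$ are sums of simple regular sheaves, clean with respect to $U'(k)$ for a fixed enlargement $U'$ of $U_0$. For different $\theta$ they lie on different components. By Theorem~\ref{fe} and Proposition~\ref{deepsimple}, for $k\gg0$ and $\theta\ne\theta'$ we have
$$\Hom\big(\Eis_{P^-}(H_{V(\theta),x_i}S(D)),\ \Eis_P(\varepsilon H_{V(\theta'),x_i}S(D))\big)=0 .$$
Hence $H_{V,x_i}(\varphi_{S(D)})$ commutes with $e_{x_i}$. So the isomorphism $H_D(\varphi_{S(D)})$ commutes with all the $e_i$, and it restricts to an isomorphism between the images of $e_1\cdots e_k$. This restriction is $\psi_S$.

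This proves the first assertion of Theorem~\ref{funct}. The second follows, since on each component all cuspidal sheaves are clean with respect to one open substack. \qed

\section{The principal case}

\ssec{A lemma on abelian varieties}

\sssec{}
Let ${\mathsf A}$ be an abelian variety over a finite field. The $\ell$-adic characters $\chi$ of its geometric pro-$\ell$ fundamental group form an irreducible noetherian space. Let $\cL_\chi$ be the corresponding local systems. We use three facts from \cite{We}.

\begin{enumerate}
\item[(i)] For a sheaf $K$, the condition $R\Gamma({\mathsf A},K\otimes\cL_\chi)=0$ is open. This follows from the coherence of the Fourier--Mellin transform.
\item[(ii)] If $K$ is simple, then $R\Gamma({\mathsf A},K\otimes\cL_\chi)$ is concentrated in degree $0$ for $\chi$ in a non-empty open set. Its Euler characteristic equals that of $K$ (Theorem 2 of \emph{loc.\ cit.}).
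\item[(iii)] A simple sheaf of Euler characteristic zero is, up to a shift and a twist by a rank one local system, a pull-back from ${\mathsf A}/{\mathsf B}$ for a non-zero abelian subvariety ${\mathsf B}$ (Theorem 3 of \emph{loc.\ cit.}).
\end{enumerate}

\begin{lem}\label{abvar}
If $R\Gamma({\mathsf A},K)=0$, then $R\Gamma({\mathsf A},K')=0$ for every constituent $K'$ of $K$.
\end{lem}

\begin{proof}
Let $K'$ be a constituent with $R\Gamma({\mathsf A},K')\ne0$. If (iii) applies to it, the local system in (iii) must be trivial on ${\mathsf B}$. By induction, there is an abelian subvariety ${\mathsf B}(K')$, possibly zero, such that $K'$ is the shifted pull-back of a simple sheaf on ${\mathsf A}/{\mathsf B}(K')$ with non-zero Euler characteristic.

Suppose that such constituents exist, and let ${\mathsf B}$ be minimal among the ${\mathsf B}(K')$. Twist by a general character $\chi$ of ${\mathsf A}/{\mathsf B}$. By (i), $K$ stays acyclic, and so do its acyclic constituents. A constituent with ${\mathsf B}(K')\not\subset{\mathsf B}$ becomes acyclic, since $\chi$ is non-trivial on ${\mathsf B}(K')$. The remaining constituents have ${\mathsf B}(K')={\mathsf B}$. By (ii), the lowest cohomology of each of their twists lies exactly in degree $-\dim{\mathsf B}$.

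Refine the perverse filtration of $K$ by composition series. Let $K'[-i]$ be the first subquotient of the last kind. After twisting, the earlier subquotients are acyclic, and the later ones have cohomology in degrees $\ge i-\dim{\mathsf B}$. So $H^{-\dim{\mathsf B}}({\mathsf A},K'\otimes\cL_\chi)$ embeds into $H^{i-\dim{\mathsf B}}({\mathsf A},K\otimes\cL_\chi)=0$, a contradiction.
\end{proof}

\ssec{Proof of Theorem~\ref{princ}}

\sssec{}
We begin with (a). We may assume that $S$ lives on one component. Up to a shift, $\Av^n_\alpha$ is convolution, by means of $\alpha$, with the $!$-direct image of $\Ql$ under $X^{(n)}\to\Pic^n$. For $n>2g-2$ this map is the complement of the zero section in a vector bundle. So the direct image is an extension of two shifted constant sheaves. Convolution with a constant sheaf is $\mathfrak f^{\alpha*}\mathfrak f^\alpha_!$, restricted to one component. Hence $\mathfrak f^\alpha_!S=0$ implies that $S$ is $\alpha$-regular. The converse follows from
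$$\mathfrak f^\alpha_!\Av^n_\alpha S\simeq\mathfrak f^\alpha_!S\otimes R\Gamma(X^{(n)},\Ql)\la n\ra .$$

After extending $\Fq$, our component is ${\mathsf A}\times BT$, where ${\mathsf A}$ is a power of the Jacobian. Let ${\mathsf J}\subset{\mathsf A}$ be the image of the Jacobian under $\alpha$, and let $K$ be the pull-back of $S$ to ${\mathsf A}$. Up to a shift, the constituents of $K$ are the pull-backs of those of $S$. The direct image of $K$ to ${\mathsf A}/{\mathsf J}$ is a shifted cone of an Euler class acting on the pull-back of $\mathfrak f^\alpha_!S$. Since $\mathfrak f^\alpha_!S$ is bounded above, it vanishes if and only if this direct image does.

Suppose that $S$ is $\alpha$-regular and that a constituent $K'$ of $K$ has non-zero direct image to ${\mathsf A}/{\mathsf J}$. This direct image is pure, so its trace function over some finite field is non-zero. By Fourier inversion there is a character sheaf $\cL$ on ${\mathsf A}/{\mathsf J}$ with $R\Gamma({\mathsf A},K'\otimes\cL)\ne0$. But $R\Gamma({\mathsf A},K\otimes\cL)=0$, which contradicts Lemma~\ref{abvar}. This proves (a).

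\sssec{}
Every sheaf on $\Bun_T$ is cuspidal. So (b) and (c) follow from (a) and Theorems~\ref{exact} and \ref{hom}.

For (d), identify $\Bun_T$ with $\Pic$. The non-trivial element $w$ acts by $\cL\mapsto\cL^{-1}\otimes\Omega^{-1}$, which preserves $\Pic^{1-g}$. Choose a rank one local system $E$ on $X$ of geometric order $2$, and let $S$ be the corresponding simple sheaf on $\Pic^{1-g}$. It is regular because $E$ is non-trivial. Translations preserve the geometric isomorphism class of a character sheaf, and inversion replaces $E$ by $E^{-1}\simeq E$. So $w\cdot S\simeq S$.

By Theorems~\ref{exact} and \ref{hom}, $\Eis_B(S)$ is a semisimple perverse sheaf with a two-dimensional algebra of endomorphisms. It is therefore the sum of two non-isomorphic simple sheaves. \qed

\end{document}
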